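\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n}}

\begin{document}

\title[Multilinear Hardy--Littlewood--Sobolev systems]{Classification of nonnegative solutions to multilinear Hardy--Littlewood--Sobolev systems and of critical metrics for spectral zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the nonnegative solutions of the Euler--Lagrange system of Beckner's conformally invariant multilinear Hardy--Littlewood--Sobolev inequality, in every dimension, for any number of functions and any connected interaction graph. Only local integrability is assumed. In the critical case every nontrivial solution is a standard bubble, and in the subcritical cases there is none (Theorem \ref{Thm0}). We also prove that, for every real $s>n/2$, the round metrics are the only critical metrics of the zeta function of the conformal Laplacian in the standard conformal class of $\Sn$ (Theorem \ref{Thm1}). The proofs use the method of moving spheres. The positivity that the method needs comes from Griffiths' inequality for the Ising model in the first problem, and from a two-variable parabolic comparison in the second.
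\end{abstract}

\maketitle

{\small {\bf Keywords:} Multilinear Hardy--Littlewood--Sobolev inequality; Selberg integrals; Spectral zeta functions; Griffiths' inequality; Method of moving spheres.

{\bf 2020 MSC} Primary: 45G15; Secondary: 35B06, 35B53, 58J50.}

\section{Introduction}

The main object of this paper is the multilinear Hardy--Littlewood--Sobolev system
\begin{equation}\label{IS}
u_{i}(x_{i})=\int_{(\R^{n})^{N-1}}K(x_{1},\dots,x_{N})\prod_{j\neq i}u_{j}^{p_{j}}(x_{j})\,dx_{j},\qquad u_{i}\geq0,\quad 1\leq i\leq N,
\end{equation}
where $n\geq1$, $N\geq2$ and
\[
K(x_{1},\dots,x_{N}):=\prod_{i<j}|x_{i}-x_{j}|^{-\gamma_{ij}},\qquad \gamma_{ij}=\gamma_{ji}\geq0 .
\]
The \emph{interaction graph} has vertex set $[N]:=\{1,\dots,N\}$, and its edges are the pairs with $\gamma_{ij}>0$. We assume throughout that this graph is connected and that $\gamma_{i}:=\sum_{j\neq i}\gamma_{ij}<2n$ for every $i$. We write
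\[
q_{i}:=\frac{2n}{\gamma_{i}},\qquad r_{i}:=\frac{2n}{2n-\gamma_{i}},\qquad p_{i}^{*}:=q_{i}-1,\qquad \gamma(J):=\sum_{\{i,j\}\subset J}\gamma_{ij}\quad(J\subset[N]).
\]
The kernel $K$ is locally integrable exactly when
\begin{equation}\label{S}
\gamma(J)<n(|J|-1)\qquad\text{for all } J\subset[N] \text{ with } |J|\geq2
\end{equation}
(see Section 2.1). This is also the condition for the convergence of the Selberg integral
\[
S:=\frac{1}{|\Sn|}\int_{(\Sn)^{N}}\prod_{i<j}|\xi_{i}-\xi_{j}|^{-\gamma_{ij}}\,d\xi_{1}\cdots d\xi_{N}.
\]

Multilinear forms with such kernels occur in Fourier restriction theory \cite{Ch} and in the study of traces of conformally covariant operators \cite{Mo}; see also \cite{GM}. When \eqref{S} holds, Beckner's inequality \cite{Be} states that, for all $f_{i}\geq0$,
\begin{equation}\label{Beckner}
\Lambda(f_{1},\dots,f_{N}):=\int_{(\R^{n})^{N}}K\prod_{i=1}^{N}f_{i}(x_{i})\,dx_{i}\leq S\,|\Sn|^{1-\sum_{i}1/r_{i}}\prod_{i=1}^{N}\|f_{i}\|_{L^{r_{i}}(\R^{n})} .
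\end{equation}
Equality holds for $f_{i}=(1+|x|^{2})^{-n/r_{i}}$. After normalization, the Euler--Lagrange system of \eqref{Beckner} is \eqref{IS} with $u_{i}=f_{i}^{r_{i}-1}\in L^{q_{i}}(\R^{n})$ and $p_{i}=p_{i}^{*}$.

For $N=2$, \eqref{Beckner} is Lieb's sharp Hardy--Littlewood--Sobolev inequality \cite{Lieb}. Lieb asked whether its optimizers are the only positive solutions of the Euler--Lagrange equation. For the scalar equation with Newtonian kernel, this is the classification theorem of Caffarelli, Gidas and Spruck \cite{CGS}. The general question was answered by Chen, Li and Ou \cite{CLO} with moving planes in integral form, and by Li \cite{Li} with the method of moving spheres of Li and Zhu \cite{LZ}. Systems of two equations were treated by Chen, Li and Ou \cite{CLO1} and Hang \cite{Ha}. Recently Guo, Hu, Peng and Yuan \cite{GHPY} classified the solutions of the critical Lane--Emden system without integrability assumptions.

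In all these works each integral couples two points. The case where the interaction graph is a tree is of the same nature, since the right-hand side of \eqref{IS} can then be computed by successive convolutions. This is no longer possible once the graph contains a cycle. To the best of our knowledge, the counterpart of Lieb's question for \eqref{Beckner} has not been answered for any such graph, even for the triangle. Our first theorem answers it in full.

\begin{thm}\label{Thm0}
Assume $0<p_{i}\leq p_{i}^{*}$ for all $i$. Let $u_{i}\in L^{q_{i}}_{loc}(\R^{n})$, $1\leq i\leq N$, satisfy \eqref{IS} almost everywhere. If \eqref{S} holds and $p_{i}=p_{i}^{*}$ for all $i$, then either all $u_{i}$ vanish, or there are $\mu>0$ and $x_{0}\in\R^{n}$ such that
\begin{equation}\label{bubble}
u_{i}(x)=\left(\frac{C_{0}\,\mu}{1+\mu^{2}|x-x_{0}|^{2}}\right)^{\gamma_{i}/2}\quad\text{for all } i,\qquad C_{0}:=2S^{-\frac{1}{n(N-1)-\gamma([N])}} .
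\end{equation}
Conversely, \eqref{bubble} is a solution in this case. If \eqref{S} fails, or if $p_{i}<p_{i}^{*}$ for some $i$, then all $u_{i}$ vanish.
\end{thm}

\begin{rem}
In particular, every nonnegative critical point of the quotient associated with \eqref{Beckner} is a maximizer. No decay at infinity is assumed. The local hypothesis cannot be lowered to $L^{q}_{loc}$ with $q<q_{i}$: already for $N=2$, a multiple of $|x|^{-\gamma_{12}/2}$ solves the critical system (see \cite{Li}).
\end{rem}

The proof meets two difficulties that do not occur for $N=2$. The first concerns the comparison of $u_{i}$ with its Kelvin transform. For $N=2$ their difference is the integral of another such difference against a positive kernel. For $N\geq3$, each of the $N-1$ integration variables may lie on either side of the sphere, and the resulting terms have no common sign. We record the side of each variable by a spin $\pm1$. The kernel then becomes the Gibbs weight of a ferromagnetic Ising model on the interaction graph, and the difference becomes a magnetization. Its sign is given by the first inequality of Griffiths \cite{Gr,KS} (Lemma \ref{Ising}). Correlation inequalities were combined with reflections on lattices by Messager and Miracle-Sol\'e \cite{MM}. Splitting a multiple integral according to the sides of a mirror is the basis of the rearrangement inequalities in \cite{BS,Mo}. From Lemma \ref{Ising} we derive a narrow region principle (Theorem \ref{NRP}). As in the principles of Dai, Fang and Qin \cite{DFQ} and Dai and Liu \cite{DL} for Hartree nonlinearities, the negative part under the nonlocal term is estimated by its supremum.

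The second difficulty is regularity. The exponents $p_{i}^{*}$ may all be less than $1$, and then the usual contraction argument in Lebesgue spaces does not apply. We argue instead with the measure $K\prod_{j}u_{j}^{p_{j}}dx_{j}$ and with the index at which the suitably scaled solution is largest (Lemma \ref{regular}).

Our second problem comes from spectral geometry. Let $n\geq3$, and let $g$ be a smooth metric on $\Sn$ conformal to the standard one. We call $g$ \emph{round} if it has constant sectional curvature. Let $\lambda_{k}>0$, $\varphi_{k}$ and $H_{t}(\xi,\eta)$ be the eigenvalues, orthonormal eigenfunctions and heat kernel of the conformal Laplacian $L_{g}=-\Delta_{g}+\frac{n-2}{4(n-1)}R_{g}$. For $s>n/2$, put
\begin{equation}\label{zeta}
\zeta_{g}(s,\xi):=\sum_{k}\lambda_{k}^{-s}\varphi_{k}^{2}(\xi)=\frac{1}{\Gamma(s)}\int_{0}^{\infty}t^{s-1}H_{t}(\xi,\xi)\,dt,\qquad \zeta_{g}(s):=\sum_{k}\lambda_{k}^{-s}.
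\end{equation}
The derivative of $\zeta_{e^{2\epsilon\omega}g}(s)$ at $\epsilon=0$ is $2s\int\omega\,\zeta_{g}(s,\cdot)\,dV_{g}$ (see \cite{BO}). Hence $g$ is critical among conformal metrics of the same volume if and only if $\zeta_{g}(s,\cdot)$ is constant. Morpurgo \cite{Mo} proved sharp inequalities for such zeta functions, with the round metrics as extremals. We show that there are no other critical metrics.

\begin{thm}\label{Thm1}
Let $n\geq3$, and let $g$ be a smooth metric conformal to the standard metric of $\Sn$. Let $\phi:(0,\infty)\to[0,\infty)$ be nondecreasing and not identically zero. If
\begin{equation}\label{const}
\int_{0}^{\infty}\phi(t)H_{t}(\xi,\xi)\,dt\quad\text{is finite and independent of }\xi\in\Sn,
\end{equation}
then $g$ is round. In particular, if $\zeta_{g}(s,\cdot)$ is constant for one real $s>n/2$, then $g$ is round.
\end{thm}

\begin{rem}
If $H_{t}(\xi,\xi)$ were independent of $\xi$ for every $t$, its short time expansion would give constant scalar curvature, and Obata's theorem \cite{Ob} would apply. Condition \eqref{const} is a single nonlocal equation, to which that argument does not apply.
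\end{rem}

At integer points, Theorem \ref{Thm0} gives the same rigidity for operators of any order below the dimension. For $n\geq1$ and $0<\alpha<n$, let $A_{\alpha}^{g}$ be the conformally covariant operator of order $\alpha$ on $(\Sn,g)$. It corresponds to $(-\Delta)^{\alpha/2}$ under stereographic projection, and it is the GJMS operator when $\alpha$ is an even integer.

\begin{cor}\label{Cor1}
Let $0<\alpha<n$, let $N>n/\alpha$ be an integer, and let $g$ be a smooth metric conformal to the standard metric of $\Sn$. If the kernel of $(A_{\alpha}^{g})^{-N}$ is constant on the diagonal, then $g$ is round.
\end{cor}

Theorem \ref{Thm0} is proved in Section 2, Theorem \ref{Thm1} in Section 3, and Corollary \ref{Cor1} in Section 4.

We write $B_{R}:=B_{R}(0)$. The letters $c$ and $C$ stand for positive constants, which may change from one occurrence to the next. They may depend on the exponents, on the solution, and on a radius $R$ once it has been fixed.

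\section{Proof of Theorem \ref{Thm0}}

For nonnegative measurable $g=(g_{1},\dots,g_{N})$, define
\[
T_{i}(g)(x_{i}):=\int_{(\R^{n})^{N-1}}K\prod_{j\neq i}g_{j}(x_{j})\,dx_{j}.
\]
Put $f_{j}:=u_{j}^{p_{j}}$. Since $p_{j}r_{j}\leq q_{j}$ and $p_{j}+1\leq q_{j}$, we have $f_{j}\in L^{r_{j}}_{loc}$ and $u_{j}f_{j}\in L^{1}_{loc}$. After a change on a null set, $u_{i}=T_{i}(f)$ everywhere, with values in $[0,\infty]$.

If one $u_{j}$ vanishes almost everywhere, then all of them do. So we assume from now on that none vanishes. As $K$ is bounded below by a positive constant on bounded sets, it follows that
\begin{equation}\label{lower}
\inf_{B_{R}}u_{i}>0\qquad\text{for all } i \text{ and all } R>0 .
\end{equation}

\subsection{Local estimates and regularity}

For $J\subset[N]$, let $K_{J}$ be the product of those factors of $K$ whose two indices lie in $J$. Fix $i\in J$ and suppose $|J|\geq2$. Then $K_{J}$ is a positive function of $y=(x_{j}-x_{i})_{j\in J\setminus\{i\}}\in\R^{n(|J|-1)}$, homogeneous of degree $-\gamma(J)$. It is therefore locally integrable if and only if $\gamma(J)<n(|J|-1)$ and it is integrable over $\{1\leq|y|\leq2\}$. Near a point of this shell, $K_{J}\leq C\prod K_{J'}$, where $J'$ runs over the clusters of coinciding points, which are proper subsets of $J$. By induction on $|J|$, \eqref{S} implies that every $K_{J}$ is locally integrable. Conversely, $K\geq cK_{J}$ on bounded sets, so local integrability of $K$ implies \eqref{S}. Using stereographic charts, we see that \eqref{S} is also equivalent to $S<\infty$.

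By \eqref{lower}, we have $\int_{B_{R}^{N}}K\leq C\int_{B_{R}}u_{1}<\infty$ for every $R$. Hence \emph{the existence of a nontrivial solution forces \eqref{S}}. In particular \eqref{Beckner} is available, and for $i\in I\subset[N]$,
\begin{equation}\label{scal}
\int_{B_{\rho}(x_{i})^{I\setminus\{i\}}}K_{I}\prod_{j\in I\setminus\{i\}}dx_{j}=C\rho^{\,n(|I|-1)-\gamma(I)} .
\end{equation}

For nonempty $I\subset[N]$ and $k\notin I$, put $\gamma_{Ik}:=\sum_{j\in I}\gamma_{jk}$ and $\beta_{I}:=\frac12\sum_{k\notin I}\gamma_{Ik}$. Then
\begin{equation}\label{count}
n|I|-\gamma(I)=\beta_{I}+\sum_{j\in I}\frac{n}{r_{j}} .
\end{equation}
Since the graph is connected, $\beta_{I}>0$ unless $I=[N]$. Define $\Phi_{[N]}:=1$ and, for $I\neq[N]$,
\[
\Phi_{I}(x,s):=\int_{\{|x_{k}-x|\geq2s\ \forall k\notin I\}}K_{[N]\setminus I}\prod_{k\notin I}\frac{f_{k}(x_{k})}{|x_{k}-x|^{\gamma_{Ik}}}\,dx_{k}.
\]
This function is nonincreasing in $s$. If $|x_{j}-x|\leq s$ for $j\in I$ and $|x_{k}-x|\geq2s$ for $k\notin I$, then
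\begin{equation}\label{factor}
C^{-1}K\leq K_{I}\,K_{[N]\setminus I}\prod_{k\notin I}|x_{k}-x|^{-\gamma_{Ik}}\leq CK .
\end{equation}

\begin{lem}\label{split}
(i) If $I\neq[N]$, then $\Phi_{I}$ is finite, and $s^{\beta_{I}}\Phi_{I}(x,s)\to0$ as $s\to0$, uniformly for $x$ in bounded sets.

(ii) If $0\leq g_{j}\leq f_{j}$ for all $j$, then for every $x=x_{i}\in\R^{n}$ and every $\rho>0$,
\begin{equation}\label{spl}
T_{i}(g)(x)\leq C\sum_{I\ni i}\Phi_{I}(x,2^{-N}\rho)\int_{B_{\rho}(x)^{I\setminus\{i\}}}K_{I}\prod_{j\in I\setminus\{i\}}g_{j}(x_{j})\,dx_{j}.
\end{equation}
Here $C$ depends only on $N$ and the $\gamma_{jk}$. If some $g_{j}$ vanishes outside $B_{2^{-N}\rho}(x)$, only the sets $I$ containing $j$ are needed.
\end{lem}

\begin{proof}
(ii) One of the $N$ annuli $\{2^{-m}\rho<|y-x|<2^{1-m}\rho\}$, $1\leq m\leq N$, contains none of the $N-1$ points $x_{j}$, $j\neq i$. Let $I$ be the set of indices with $|x_{j}-x|\leq2^{-m}\rho$. Apply \eqref{factor} with $s=2^{-m}\rho$, and sum over $m$ and $I$.

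(i) Take $i\in I$. By \eqref{factor} and \eqref{lower}, $\Phi_{I}(x,s)$ is at most a finite multiple of $\int_{B_{s}(x)}u_{i}$, so it is finite.

Next we localize \eqref{Beckner}. Let $I_{0}\neq\emptyset$. Suppose that $g_{j}\geq0$ is supported in $B_{R}$ for $j\in I_{0}$, and that $g_{k}=f_{k}$ for $k\notin I_{0}$. We claim that
\begin{equation}\label{locB}
\Lambda(g)\leq C\prod_{j\in I_{0}}\|g_{j}\|_{L^{r_{j}}} .
\end{equation}
Put $s_{m}:=2^{m}R$. Wherever the integrand is nonzero, one of the annuli $\{s_{m}<|y|<2s_{m}\}$, $0\leq m<N$, contains none of the points. Hence \eqref{factor} gives
\[
\Lambda(g)\leq C\sum_{m=0}^{N-1}\sum_{I\supset I_{0}}\Phi_{I}(0,s_{m})\int_{B_{s_{m}}^{I}}K_{I}\prod_{j\in I}g_{j}(x_{j})\,dx_{j}.
\]
We have $K_{I}\leq CK$ on $B_{s_{m}}^{N}$. Apply \eqref{Beckner} to the functions $g_{j}\mathbf{1}_{B_{s_{m}}}$ for $j\in I$ and $\mathbf{1}_{B_{s_{m}}}$ for the other indices. It bounds the last integral by $C\prod_{j\in I}\|g_{j}\|_{L^{r_{j}}(B_{s_{m}})}$. Since $f_{k}\in L^{r_{k}}_{loc}$, \eqref{locB} follows.

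Now let $x\in B_{R}$ and $s\leq1$. Use \eqref{locB} in $B_{R+2}$ with $I_{0}=I$ and $g_{j}=\mathbf{1}_{B_{s}(x)}$ for $j\in I$. By \eqref{factor}, its left side is at least $cs^{n|I|-\gamma(I)}\Phi_{I}(x,s)$. So \eqref{count} yields
\begin{equation}\label{Phibd}
s^{\beta_{I}}\Phi_{I}(x,s)\leq C .
\end{equation}
For $k\notin I$, repeat this with $I_{0}=I\cup\{k\}$ and $g_{k}=f_{k}\mathbf{1}_{B_{2\sqrt{s}}(x)}$. This estimates the part of $\Phi_{I}(x,s)$ on which $|x_{k}-x|<2\sqrt{s}$. The part on which this happens for no $k$ is $\Phi_{I}(x,\sqrt{s})$, to which \eqref{Phibd} applies. Therefore
\[
s^{\beta_{I}}\Phi_{I}(x,s)\leq C\sum_{k\notin I}\|f_{k}\|_{L^{r_{k}}(B_{2\sqrt{s}}(x))}+Cs^{\beta_{I}/2},
\]
and the right side tends to $0$ uniformly for $x\in B_{R}$.
\end{proof}

\begin{lem}\label{regular}
Each $u_{i}$ belongs to $L^{\infty}_{loc}(\R^{n})$.
\end{lem}

\begin{proof}
Fix $R\geq1$. Set $V_{i}(x):=(R-|x|)\,u_{i}^{2/\gamma_{i}}(x)$ in $B_{R}$, and $V_{i}:=0$ outside $B_{R}$. Let $\mathfrak{m}$ be the measure $K\prod_{j}f_{j}(x_{j})\,dx_{j}$ on $(\R^{n})^{N}$. Its $i$-th marginal is $u_{i}f_{i}\,dx$, which is finite on $B_{R}$. For $t\geq2R$, consider the subsets of $(\R^{n})^{N}$ given by
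\[
A_{i}:=\{V_{i}(x_{i})\geq t\},\qquad E_{i}:=A_{i}\cap\{V_{j}(x_{j})\leq V_{i}(x_{i})\text{ for all } j\}.
\]
Then $A:=\bigcup_{i}A_{i}=\bigcup_{i}E_{i}$ has finite measure. We will show that, for $t$ large,
\begin{equation}\label{half}
\mathfrak{m}(E_{i})\leq\frac{1}{2N}\,\mathfrak{m}(A_{i})\qquad\text{for all } i .
\end{equation}
Summing over $i$ then gives $\mathfrak{m}(A)\leq\frac12\mathfrak{m}(A)$. Thus $\mathfrak{m}(A)=0$ and $V_{i}<t$ almost everywhere, which proves the lemma.

Take $x$ with $t\leq V_{i}(x)<\infty$, and put
\[
\ell:=u_{i}^{-2/\gamma_{i}}(x),\qquad g_{j}:=f_{j}\mathbf{1}_{\{V_{j}\leq V_{i}(x)\}} .
\]
Then $\ell\leq(R-|x|)/t\leq R/t\leq1$, and $R-|y|\geq\frac12(R-|x|)$ for $y\in B_{\ell}(x)$. For such $y$, the inequality $V_{j}(y)\leq V_{i}(x)$ implies $u_{j}^{2/\gamma_{j}}(y)\leq2/\ell$. Since $p_{j}\gamma_{j}/2\leq n/r_{j}$, we obtain
\[
g_{j}\leq(2/\ell)^{n/r_{j}}\qquad\text{in } B_{\ell}(x).
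\]
Apply \eqref{spl} with $\rho=\delta\ell$, where $0<\delta<1$. By \eqref{scal}, \eqref{count} and $\ell^{-\gamma_{i}/2}=u_{i}(x)$,
\[
\frac{T_{i}(g)(x)}{u_{i}(x)}\leq C\delta^{\,n(N-1)-\gamma([N])}+C\delta^{-\gamma_{i}/2}\sum_{I\ni i,\ I\neq[N]}\rho^{\beta_{I}}\Phi_{I}(x,2^{-N}\rho).
\]
By \eqref{S}, we can fix $\delta$ so that the first term is at most $\frac{1}{4N}$. Since $\rho\leq R/t$, Lemma \ref{split}(i) shows that the second term is at most $\frac{1}{4N}$ for $t$ large, uniformly in $x$. So $T_{i}(g)(x)\leq\frac{1}{2N}u_{i}(x)$. Multiplying by $f_{i}(x)$ and integrating over $\{V_{i}\geq t\}$, we arrive at \eqref{half}.
\end{proof}

For $j\neq i$ and measurable $E\subset\R^{n}$, let $T_{ij}^{E}$ denote $T_{i}(f)$ with $f_{j}$ replaced by $f_{j}\mathbf{1}_{E}$.

\begin{lem}\label{small}
For all $R,\epsilon>0$ there is $\eta>0$ such that $T_{ij}^{E}\leq\epsilon$ in $B_{R}$ whenever $E\subset B_{R}$ and $|E|\leq\eta$. Moreover, each $u_{i}$ is finite and continuous on $\R^{n}$.
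\end{lem}

\begin{proof}
Let $x\in B_{R}$, and use Lemma \ref{split}(ii) with $\rho=2^{N+1}R$. The factors $\Phi_{I}(x,2R)$ are bounded on $B_{R}$, by \eqref{Phibd} and monotonicity. The $f_{k}$ are locally bounded, by Lemma \ref{regular}. This shows that $u_{i}(x)<\infty$. After a translation, it also gives
\[
T_{ij}^{E}(x)\leq C\sum_{I\ni i,j}\int_{B_{\rho}^{I\setminus\{i\}}}K_{I}\big|_{x_{i}=0}\,\mathbf{1}_{E-x}(x_{j})\prod_{k\in I\setminus\{i\}}dx_{k}.
\]
The first assertion now follows from the absolute continuity of the integral.

To prove continuity at a point $z$, let $E=B_{2\delta}(z)$ and $x\in B_{\delta}(z)$. The part of $T_{i}(f)(x)$ on which some $x_{j}$, $j\neq i$, lies in $E$ is uniformly small when $\delta$ is small. On the remaining part, the kernel at $x_{i}=x$ is at most $C$ times the kernel at $x_{i}=z$. So that part is continuous at $z$ by dominated convergence.
\end{proof}

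\subsection{The method of moving spheres for multilinear nonlinearity}

For $a\in\R^{n}$ and $\lambda>0$, write
\[
B:=B_{\lambda}(a)\setminus\{a\},\qquad\kappa(x):=\frac{\lambda}{|x-a|},\qquad\sigma x:=a+\kappa^{2}(x)(x-a).
\]
The inversion $\sigma$ has Jacobian $\kappa^{2n}$, and $|\sigma x-\sigma y|=\kappa(x)\kappa(y)|x-y|$. We use two Kelvin transforms, one for potentials and one for densities:
\[
u_{i}^{\sigma}:=\kappa^{\gamma_{i}}\,u_{i}\circ\sigma,\qquad T_{i}(g)^{\sigma}:=\kappa^{\gamma_{i}}\,T_{i}(g)\circ\sigma,\qquad g_{j}^{\#}:=\kappa^{2n-\gamma_{j}}\,g_{j}\circ\sigma .
\]
With $\tau_{j}:=\gamma_{j}(p_{j}^{*}-p_{j})\geq0$, we have
\begin{equation}\label{tau}
f_{j}^{\#}=\kappa^{\tau_{j}}(u_{j}^{\sigma})^{p_{j}}\geq(u_{j}^{\sigma})^{p_{j}}\qquad\text{in } B .
\end{equation}

The next lemma is the central step of the proof.

\begin{lem}\label{Ising}
Fix $i$. Suppose that, for all $j\neq i$, we have $0\leq g_{j}\leq f_{j}$ in $\R^{n}$ and $g_{j}^{\#}\geq g_{j}$ in $B$. Then $T_{i}(g)^{\sigma}\geq T_{i}(g)$ in $B$. The inequality is strict at every point of $B$ if, in addition, all $g_{j}$ are positive and, for some $j\neq i$, $g_{j}^{\#}>g_{j}$ on a subset of $B$ of positive measure.
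\end{lem}

\begin{proof}
For $x,y\in B$, put $D(x,y):=|x-\sigma y|/\kappa(y)$. Then
\[
D^{2}(x,y)=|x-y|^{2}+\lambda^{-2}\big(\lambda^{2}-|x-a|^{2}\big)\big(\lambda^{2}-|y-a|^{2}\big),
\]
so $D$ is symmetric and $D(x,y)>|x-y|$. For distinct $x_{1},\dots,x_{N}\in B$, define
\[
J_{jk}:=\frac{\gamma_{jk}}{2}\log\frac{D(x_{j},x_{k})}{|x_{j}-x_{k}|}\geq0,\qquad K_{0}:=\prod_{j<k}\big(D(x_{j},x_{k})\,|x_{j}-x_{k}|\big)^{-\gamma_{jk}/2}.
\]
Note that $J_{jk}>0$ on the edges of the graph. Given $\varepsilon\in\{\pm1\}^{N}$, let $x_{j}^{\varepsilon}:=\sigma x_{j}$ if $\varepsilon_{j}=1$, and $x_{j}^{\varepsilon}:=x_{j}$ if $\varepsilon_{j}=-1$. Divide $|x_{j}^{\varepsilon}-x_{k}^{\varepsilon}|$ by $\kappa(x_{j})$ if $\varepsilon_{j}=1$, and by $\kappa(x_{k})$ if $\varepsilon_{k}=1$. The result is $|x_{j}-x_{k}|$ when $\varepsilon_{j}=\varepsilon_{k}$, and $D(x_{j},x_{k})$ otherwise. Hence
\begin{equation}\label{gibbs}
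K(x_{1}^{\varepsilon},\dots,x_{N}^{\varepsilon})\prod_{j:\,\varepsilon_{j}=1}\kappa^{\gamma_{j}}(x_{j})=K_{0}\exp\Big(\sum_{j<k}J_{jk}\varepsilon_{j}\varepsilon_{k}\Big).
\end{equation}

Put $e_{j}:=\frac12(g_{j}^{\#}+g_{j})(x_{j})\geq0$ and $b_{j}:=\frac12(g_{j}^{\#}-g_{j})(x_{j})\geq0$. Split each integration in $T_{i}(g)$ into the ball and its exterior, and map the exterior onto $B$ by $\sigma$. All the integrals are finite by Lemma \ref{small}. Using \eqref{gibbs}, we get, for $x_{i}\in B$,
\[
T_{i}(g)^{\sigma}(x_{i})-T_{i}(g)(x_{i})=\int_{B^{N-1}}K_{0}\,M\prod_{j\neq i}dx_{j},
\]
where
\[
M:=\sum_{\varepsilon\in\{\pm1\}^{N}}\varepsilon_{i}\prod_{j<k}\big(\cosh J_{jk}+\varepsilon_{j}\varepsilon_{k}\sinh J_{jk}\big)\prod_{j\neq i}\big(e_{j}+\varepsilon_{j}b_{j}\big).
\]
We now repeat the usual proof of Griffiths' first inequality. Expanding the products gives monomials in $\varepsilon$ with nonnegative coefficients. The sum of a monomial over $\{\pm1\}^{N}$ is $2^{N}$ if all its exponents are even, and $0$ otherwise. Therefore $M\geq0$.

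For the strict inequality, choose a simple path $P$ in the graph from $i$ to $j$. Take $\varepsilon_{k}\varepsilon_{l}\sinh J_{kl}$ on the edges of $P$ and $\cosh J_{kl}$ on all other pairs. Take $\varepsilon_{j}b_{j}$ at $j$ and $e_{k}$ at every $k\neq i,j$. Together with the factor $\varepsilon_{i}$, this gives a monomial whose exponents are all even. So
\[
M\geq2^{N}b_{j}\prod_{k\neq i,j}e_{k}\prod_{\{k,l\}\in P}\sinh J_{kl},
\]
and the right side is positive on a subset of $B^{N-1}$ of positive measure.
\end{proof}

Define
\[
B_{\lambda}^{-}(a):=\{x\in B\,:\,u_{i}^{\sigma}(x)<u_{i}(x)\text{ for some } i\}.
\]

\begin{thm}[Narrow region principle]\label{NRP}
For every $R>0$ there is $\eta(R)>0$ with the following property. If $B_{\lambda}(a)\subset B_{R}$ and $|B_{\lambda}^{-}(a)|\leq\eta(R)$, then $B_{\lambda}^{-}(a)=\emptyset$.
\end{thm}

\begin{proof}
Put $E:=B_{\lambda}^{-}(a)$, $\bar{p}:=\max\{1,p_{1},\dots,p_{N}\}$ and
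\[
\theta:=\max_{i}\,\sup_{B}\Big(1-\frac{u_{i}^{\sigma}}{u_{i}}\Big)_{+}\in[0,1].
\]
By \eqref{tau}, we have $f_{j}^{\#}\geq f_{j}$ in $B\setminus E$, and $f_{j}^{\#}\geq(1-\theta)^{p_{j}}f_{j}\geq(1-\bar{p}\theta)f_{j}$ in $E$. Let $g_{j}:=\min\{f_{j},f_{j}^{\#}\}$ in $B$, and $g_{j}:=f_{j}$ elsewhere. Then
\[
g_{j}^{\#}=f_{j}^{\#}\geq g_{j}\quad\text{in } B,\qquad 0\leq f_{j}-g_{j}\leq\bar{p}\,\theta f_{j}\mathbf{1}_{E}\quad\text{in }\R^{n}.
\]
Lemma \ref{Ising} and telescoping of the product give, in $B$,
\[
u_{i}^{\sigma}\geq T_{i}(g)^{\sigma}\geq T_{i}(g)\geq u_{i}-\bar{p}\,\theta\sum_{j\neq i}T_{ij}^{E}.
\]
By Lemma \ref{small} and \eqref{lower}, we can choose $\eta(R)$ so that $\bar{p}\sum_{j\neq i}T_{ij}^{E}\leq\frac12u_{i}$ in $B_{R}$ for all $i$. Then $\theta\leq\theta/2$. Hence $\theta=0$ and $E=\emptyset$.
\end{proof}

For $a\in\R^{n}$, let
\[
\bar{\lambda}(a):=\sup\{\lambda>0\,:\,B_{\lambda'}^{-}(a)=\emptyset\text{ for all } 0<\lambda'\leq\lambda\}.
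\]
Small balls have small measure, so Theorem \ref{NRP} shows that $\bar{\lambda}(a)\in(0,+\infty]$ is well defined.

\begin{lem}\label{stop}
If $\bar{\lambda}(a)<+\infty$ for some $a$, then $p_{i}=p_{i}^{*}$ for all $i$. Moreover, for this $a$ and $\lambda=\bar{\lambda}(a)$, we have $u_{i}^{\sigma}\equiv u_{i}$ in $\R^{n}\setminus\{a\}$ for all $i$.
\end{lem}

\begin{proof}
Let $\lambda=\bar{\lambda}(a)$. By continuity, $u_{j}^{\sigma}\geq u_{j}$ in $B$ for all $j$. So $f_{j}^{\#}\geq f_{j}$ in $B$ by \eqref{tau}.

Suppose that $f_{j}^{\#}\not\equiv f_{j}$ in $B$ for some $j$. Lemma \ref{Ising} with $g=f$ gives $u_{i}^{\sigma}>u_{i}$ in $B$ for all $i\neq j$. Then $f_{i}^{\#}>f_{i}$ in $B$ for these $i$, and a second application gives $u_{j}^{\sigma}>u_{j}$ in $B$. By continuity in the radius, each point of $B$ lies outside $B_{\lambda'}^{-}(a)$ when $\lambda'$ is close enough to $\lambda$. Thus $|B_{\lambda'}^{-}(a)|\to0$ as $\lambda'\downarrow\lambda$, by dominated convergence. Theorem \ref{NRP} now shows that $B_{\lambda'}^{-}(a)=\emptyset$ for all $\lambda'$ slightly larger than $\lambda$. This contradicts the definition of $\bar{\lambda}(a)$.

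Hence $\kappa^{\tau_{j}}(u_{j}^{\sigma})^{p_{j}}=u_{j}^{p_{j}}$ in $B$ for all $j$. Since $\kappa>1$ and $u_{j}^{\sigma}\geq u_{j}>0$ there, we conclude that $\tau_{j}=0$ and $u_{j}^{\sigma}=u_{j}$ in $B$. The identity extends to $\R^{n}\setminus\{a\}$, because the Kelvin transform is an involution.
\end{proof}

\begin{lem}\label{finite}
We have $\bar{\lambda}(a)<+\infty$ for every $a\in\R^{n}$, and
\begin{equation}\label{limit}
\lim_{|y|\to\infty}|y|^{\gamma_{i}}u_{i}(y)=\bar{\lambda}(a)^{\gamma_{i}}u_{i}(a)\qquad\text{for all } i .
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $\bar{\lambda}\equiv+\infty$. Given $x\neq y$ and $t>0$, take $a=x+t(x-y)$ and $\lambda^{2}=|x-a||y-a|$. Then $x\in B$ and $\sigma x=y$, so $(1+1/t)^{\gamma_{i}/2}u_{i}(y)\geq u_{i}(x)$. Letting $t\to\infty$, we see that every $u_{i}$ is a positive constant. But then $u_{1}(0)$ is a positive multiple of the integral of a positive homogeneous function over $\R^{n(N-1)}$, which is infinite. This is a contradiction.

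So $\bar{\lambda}(a)<+\infty$ for some $a$. For any such $a$, Lemma \ref{stop} gives \eqref{limit}; in particular the limit is finite. If $\bar{\lambda}(b)=+\infty$ for some $b$, then for every $\lambda$ we have $u_{i}\geq u_{i}^{\sigma}$ outside $B_{\lambda}(b)$, where $\sigma$ is the inversion in $\partial B_{\lambda}(b)$. The limit in \eqref{limit} would then be at least $\lambda^{\gamma_{i}}u_{i}(b)$ for every $\lambda$, which is impossible.
\end{proof}

\subsection{Classification of positive solutions in the critical case}

Assume $p_{i}=p_{i}^{*}$ for all $i$. We use the following lemma of Li and Zhu \cite{LZ}, in the form for continuous functions given in \cite[Lemma 5.8]{Li}.

\begin{lem}\label{LiZhu}
Let $n\geq1$ and $\nu>0$, and let $v$ be positive and continuous on $\R^{n}$. Suppose that for every $a\in\R^{n}$ there is $\lambda>0$ such that $\kappa^{\nu}\,v\circ\sigma=v$ in $\R^{n}\setminus\{a\}$. Then $v(x)=c\,(d+|x-x_{0}|^{2})^{-\nu/2}$ for some $c,d>0$ and $x_{0}\in\R^{n}$.
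\end{lem}

By Lemmas \ref{stop} and \ref{finite}, this applies to $u_{1}$ with $\nu=\gamma_{1}$. By \eqref{limit}, each $u_{i}^{1/\gamma_{i}}$ is a constant multiple of $1/\bar{\lambda}$. Hence there are $c_{i},\mu>0$ and $x_{0}\in\R^{n}$ such that
\[
u_{i}=c_{i}U_{0}^{\gamma_{i}/2},\qquad U_{0}(x):=\frac{2\mu}{1+\mu^{2}|x-x_{0}|^{2}} .
\]

It remains to decide for which constants $c_{i}$ this is a solution. Let $\xi(x)\in\Sn$ be the inverse stereographic image of $\mu(x-x_{0})$. Then $|\xi(x)-\xi(y)|^{2}=U_{0}(x)U_{0}(y)|x-y|^{2}$ and $d\xi=U_{0}^{n}\,dx$. Since $f_{j}=c_{j}^{p_{j}}U_{0}^{n-\gamma_{j}/2}$, rotation invariance on $\Sn$ gives
\[
T_{i}(f)=S\,U_{0}^{\gamma_{i}/2}\prod_{j\neq i}c_{j}^{p_{j}} .
\]
So \eqref{IS} holds if and only if $c_{i}^{q_{i}}=S\prod_{j=1}^{N}c_{j}^{p_{j}}$ for all $i$. This means that $c_{i}=t^{\gamma_{i}/(2n)}$, where $t>0$ satisfies $t=S\,t^{\sum_{j}1/r_{j}}$. By \eqref{count} and \eqref{S},
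\[
n\Big(\sum_{j}\frac{1}{r_{j}}-1\Big)=n(N-1)-\gamma([N])>0 .
\]
Thus there is exactly one such $t$, and $2t^{1/n}=C_{0}$. This proves \eqref{bubble} and its converse.

\subsection{Nonexistence of positive solutions in the remaining cases}

We saw in Section 2.1 that a nontrivial solution can exist only if \eqref{S} holds. Suppose that one exists and that $p_{i}<p_{i}^{*}$ for some $i$. Then Lemma \ref{stop} gives $\bar{\lambda}\equiv+\infty$, contrary to Lemma \ref{finite}. The proof of Theorem \ref{Thm0} is complete. \qed

\section{Proof of Theorem \ref{Thm1}}

We first turn \eqref{const} into an equation on $\R^{n}$. In stereographic coordinates $g=U^{2}|dx|^{2}$. Here $U$ is smooth and positive, and $|y|^{2}U(y)$ has a finite positive limit $U_{\infty}$ at infinity. Put
\[
k(x,y,t):=\big(U(x)U(y)\big)^{\frac{n-2}{2}}H_{t}(x,y)>0,\qquad F(x,y,t):=\int_{t}^{\infty}k(x,y,t')\,dt' .
\]
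Since $L_{g}$ is a positive operator, $H_{t}$ and its derivatives decay exponentially as $t\to\infty$. So $F$ is smooth for $t>0$, and it is symmetric in $x$ and $y$. The conformal covariance $L_{g}\psi=U^{-\frac{n+2}{2}}(-\Delta)(U^{\frac{n-2}{2}}\psi)$ gives
\begin{equation}\label{heat}
U^{2}(x)\,\partial_{t}F=\Delta_{x}F,\qquad\partial_{t}F=-k<0 .
\end{equation}
As $\int_{0}^{\infty}H_{t}\,dt$ is the Green function of $L_{g}$, it also gives
\begin{equation}\label{green}
0<F(x,y,t)\uparrow G(x,y)\qquad\text{as } t\downarrow0,
\end{equation}
where $G(x,y)=c_{n}|x-y|^{2-n}$ is the fundamental solution of $-\Delta$. Note that $G$ does not depend on $U$.

Because $H_{t}(\xi,\xi)\sim(4\pi t)^{-n/2}$ as $t\to0$, the finiteness in \eqref{const} forces $\phi(0+)=0$. We may take $\phi$ right-continuous. Then $d\phi$ is a nonzero positive measure on $(0,\infty)$. By Tonelli's theorem, \eqref{const} reads
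\begin{equation}\label{IEz}
c_{*}\,U^{n-2}(x)=\int_{(0,\infty)}F(x,x,t)\,d\phi(t)
\end{equation}
for some constant $c_{*}>0$.

Let $a$, $\lambda$, $\kappa$ and $\sigma$ be as in Section 2.2. The inversion $\sigma$ is a conformal diffeomorphism of $\Sn$, and $\sigma^{*}g=(U^{\sigma})^{2}|dx|^{2}$ with $U^{\sigma}:=\kappa^{2}\,U\circ\sigma$. In particular, $U^{\sigma}$ extends smoothly across $a$, with $U^{\sigma}(a)=U_{\infty}/\lambda^{2}$. The kernels associated with $\sigma^{*}g$ are
\[
F^{\sigma}(x,y,t)=\big(\kappa(x)\kappa(y)\big)^{n-2}F(\sigma x,\sigma y,t)\qquad\text{and}\qquad k^{\sigma}=-\partial_{t}F^{\sigma}.
\]
They are smooth across $a$. Together with $U^{\sigma}$ they satisfy \eqref{heat}, \eqref{green} and \eqref{IEz}, with the same $G$ and the same $c_{*}$.

The following lemma takes the place of Lemma \ref{Ising}. It is a two-variable relative of the parabolic comparison theorems for polarization in \cite{BrS}.

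\begin{lem}\label{para}
Suppose that $U^{\sigma}\geq U$ and $U^{\sigma}\not\equiv U$ in $\mathcal{B}:=B_{\lambda}(a)$. Then $U^{\sigma}>U$ in $\mathcal{B}$, and $\partial_{\nu}(U^{\sigma}-U)<0$ on $\partial\mathcal{B}$, where $\nu$ is the outer normal.
\end{lem}

\begin{proof}
The function $\omega:=F^{\sigma}-F$ is smooth on $\overline{\mathcal{B}}\times\overline{\mathcal{B}}\times(0,\infty)$ and symmetric in $x$ and $y$. It vanishes when both $x$ and $y$ lie on $\partial\mathcal{B}$. By \eqref{heat},
\begin{equation}\label{super}
U^{2}(x)\,\partial_{t}\omega-\Delta_{x}\omega=\big((U^{\sigma})^{2}-U^{2}\big)(x)\,k^{\sigma}(x,y,t)\geq0 .
\end{equation}
By \eqref{green} and dominated convergence, $\omega(\cdot,y,t)\to0$ in $L^{1}(\mathcal{B})$ as $t\to0$, for each $y\in\overline{\mathcal{B}}$.

Fix $y$, and suppose that $\omega(\cdot,y,\cdot)\geq0$ on $\partial\mathcal{B}\times(0,\infty)$. We claim that $\omega(\cdot,y,\cdot)\geq0$ in $\mathcal{B}\times(0,\infty)$. Let $\chi$ be a smooth, convex, nonincreasing function that vanishes on $[0,\infty)$ and satisfies $0<\chi(z)\leq|z|$ for $z<0$. Then $\chi'(\omega)=0$ for $x\in\partial\mathcal{B}$, so \eqref{super} gives
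\[
\frac{d}{dt}\int_{\mathcal{B}}U^{2}\chi(\omega)\,dx\leq\int_{\mathcal{B}}\chi'(\omega)\Delta_{x}\omega\,dx=-\int_{\mathcal{B}}\chi''(\omega)|\nabla_{x}\omega|^{2}\,dx\leq0 .
\]
The nonnegative quantity $\int_{\mathcal{B}}U^{2}\chi(\omega)\,dx$ tends to $0$ as $t\to0$. It therefore vanishes for all $t$, which proves the claim.

We apply the claim twice. If $y\in\partial\mathcal{B}$, the lateral values are zero, so $\omega(x,y,t)\geq0$ for all $x\in\overline{\mathcal{B}}$. By symmetry, this says that the lateral values are nonnegative for every $y\in\overline{\mathcal{B}}$. Hence $\omega\geq0$ everywhere.

For no $y$ and $t$ does the right side of \eqref{super} vanish identically in $x$. By the strong maximum principle, $\omega(x,y,t)>0$ for $x\in\mathcal{B}$, $y\in\overline{\mathcal{B}}$ and $t>0$. For $y\in\partial\mathcal{B}$, the parabolic Hopf lemma gives $\partial_{\nu_{x}}\omega(y,y,t)<0$. So, for each $t$, the function $x\mapsto\omega(x,x,t)$ is positive in $\mathcal{B}$ and zero on $\partial\mathcal{B}$. By symmetry, its outer normal derivative there is $2\partial_{\nu_{x}}\omega<0$.

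Finally, \eqref{IEz} gives
\[
c_{*}\big((U^{\sigma})^{n-2}-U^{n-2}\big)(x)=\int_{(0,\infty)}\omega(x,x,t)\,d\phi(t)>0\qquad\text{in }\mathcal{B}.
\]
Divide by $\lambda-|x-a|$, and let $x$ tend radially to a point of $\partial\mathcal{B}$. By Fatou's lemma the limit is positive. This is the assertion on the normal derivative.
\end{proof}

Now fix $a\in\R^{n}$. We check that $U^{\sigma}\geq U$ in $B_{\lambda}(a)$ for small $\lambda$. For a unit vector $e$, put $\psi(r):=rU(a+re)$. At $x=a+re$ with $0<r<\lambda$, the required inequality is $\psi(\lambda^{2}/r)\geq\psi(r)$. There is $r_{0}>0$, independent of $e$, such that $\psi$ increases on $(0,r_{0}]$. This settles the case $\lambda^{2}/r\leq r_{0}$. If $\lambda^{2}/r>r_{0}$, we use the bound $U(y)\geq c|y-a|^{-2}$ for $|y-a|\geq r_{0}$. It gives $U^{\sigma}(x)\geq c\lambda^{-2}$, which exceeds $U(x)$ when $\lambda$ is small.

Let $\bar{\lambda}$ be the supremum of those $\lambda$ for which the inequality holds for all radii in $(0,\lambda]$. It is finite, since $U^{\sigma}(a)=U_{\infty}/\lambda^{2}$. By continuity, the inequality also holds for the radius $\bar{\lambda}$. The function
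\[
(\lambda,z)\mapsto(U^{\sigma}-U)(a+\lambda z)
\]
is smooth on $(0,\infty)\times\overline{B_{1}}$ and vanishes for $|z|=1$. Suppose that it is not identically zero in $z$ at $\lambda=\bar{\lambda}$. By Lemma \ref{para}, it is then positive for $|z|<1$ and has negative radial derivative on $|z|=1$. These two properties persist for $\lambda$ near $\bar{\lambda}$, which contradicts the definition of $\bar{\lambda}$.

Hence $U^{\sigma}\equiv U$ for $\lambda=\bar{\lambda}$. As $a$ is arbitrary, Lemma \ref{LiZhu} gives $U=c\,(d+|x-x_{0}|^{2})^{-1}$, so $g$ is round. The last assertion of Theorem \ref{Thm1} follows from \eqref{zeta} by taking $\phi(t)=t^{s-1}$. \qed

\section{Proof of Corollary \ref{Cor1}}

Write $g=U^{2}|dx|^{2}$ as in Section 3. With respect to $dV_{g}=U^{n}dx$, the kernel of $(A_{\alpha}^{g})^{-1}$ is a positive multiple of $(U(x)U(y))^{-\frac{n-\alpha}{2}}|x-y|^{\alpha-n}$. Composing $N$ of these kernels, we see that the hypothesis says
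\begin{equation}\label{cycle}
c\,U^{n-\alpha}(x_{1})=\int_{(\R^{n})^{N-1}}\prod_{j=1}^{N}\frac{1}{|x_{j}-x_{j+1}|^{n-\alpha}}\prod_{j=2}^{N}U^{\alpha}(x_{j})\,dx_{j},\qquad x_{N+1}:=x_{1},
\end{equation}
for some $c>0$. Since $(N-1)\alpha>n-\alpha$, we may multiply $U$ by a constant and assume that $c=1$.

The kernel in \eqref{cycle} is that of the cycle graph with $\gamma_{j,j+1}=n-\alpha$; when $N=2$, it is a single edge with $\gamma_{12}=2(n-\alpha)$. In both cases $\gamma_{i}=2(n-\alpha)<2n$ and $p_{i}^{*}=\frac{\alpha}{n-\alpha}$. By cyclic symmetry, $u_{1}=\dots=u_{N}=U^{n-\alpha}$ is a positive continuous solution of \eqref{IS} with $p_{i}=p_{i}^{*}$. Theorem \ref{Thm0} gives
\[
U(x)=\frac{C_{0}\,\mu}{1+\mu^{2}|x-x_{0}|^{2}},
\]
so $g$ is round. \qed

\end{document}
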